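\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\tr}{{\mathsf t}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cY}{\mathcal Y}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]

\begin{document}

\title{Superelliptic equations that are almost never soluble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix an even integer $m\ge4$. We show that all but $O(H^{m+1-\delta})$ of the integer polynomials of degree $m$ and height at most $H$ take no square value at any integer. Thus, in each fixed genus, $100\%$ of hyperelliptic curves $z^2=f(x)$ have no integral point. This proportion was previously known to approach $100\%$ only as the genus grows. We also show that, for odd $k\ge3$, there are only $O(H^{1-\delta})$ integers $d\le H$ for which some $d$ consecutive positive $k$-th powers add up to a $k$-th power; the case $k=3$ goes back to Euler. The main tool is a gap principle that compares integral points on \emph{different} curves of a family.
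\end{abstract}
\maketitle

\section{Introduction}

Let $f\in\Z[X]$ have degree $m\ge3$ and no repeated root, and let $n\ge2$. Siegel proved that the superelliptic equation
\begin{equation}\label{eq:super}
f(x)=z^n
\end{equation}
has finitely many solutions in integers $x$, $z$. Baker made this effective, and Schinzel and Tijdeman \cite{ST} bounded $n$ as well. We shall need the following form of Baker's result, due to B\'erczes, Evertse and Gy\H{o}ry \cite[Theorems 2.1 and 2.2]{BEG}: if the \emph{height} of $f$ (the largest modulus of a coefficient) is at most $H$, then every solution satisfies
\begin{equation}\label{eq:baker}
\log\max(1,|x|)\le c_1H^{c_2},
\end{equation}
where $c_1$, $c_2$ depend only on $m$ and $n$.

Individual equations have been solved completely, often with great effort. For instance, Bennett, Patel and Siksek \cite{BPS} treat $f(x)=(x-1)^k+x^k+(x+1)^k$ for $k=5$ and $6$, and find only trivial solutions. One expects a typical equation \eqref{eq:super} to have no solution at all, but \eqref{eq:baker} leaves far too many values of $x$ for a counting argument.

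The strongest results in this direction concern $n=2$ and come from $2$-descent. Bhargava \cite{Bh} showed that the curves $z^2=f(x)$ with $m=2g+2$ that have a rational point form a set of upper density $o(2^{-g})$ as $g\to\infty$; see \cite{BSW,PoSt,Sw} for related theorems. For a fixed genus these methods bound the density by a positive constant. As far as we know, the density was not known to be zero in any genus, even for integral points. Our main result settles the integral case.

\begin{thm}\label{thm:1}
Let $m\ge4$ be even. There is $\delta=\delta(m)>0$ such that the number of $f\in\Z[X]$ of degree $m$ and height at most $H$ for which
\[
f(x)=z^2,\qquad x,~z\in\Z,
\]
has a solution is $O(H^{m+1-\delta})$.
\end{thm}

There are $\asymp H^{m+1}$ polynomials in all. So for almost all of them \eqref{eq:super} is insoluble for every even $n$. Taking $f(0)$ to be a square shows that $\delta\le1/2$.

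Our second result concerns the family from which the equations of \cite{BPS} are drawn,
\begin{equation}\label{eq:sum}
(x+1)^k+(x+2)^k+\cdots+(x+d)^k=z^n .
\end{equation}
The classical case is $n=k$, beginning with Euler's $3^3+4^3+5^3=6^3$. For $k=n=3$ Pagliani found solutions for infinitely many $d$ (see \cite[pp.~582--588]{Di}), and \cite{BPS2} solves \eqref{eq:sum} for $k=3$ and $d\le50$. For even $k$, Patel and Siksek \cite{PS} proved that \eqref{eq:sum} is insoluble for almost all $d$. Their proof uses primes modulo which the $k$-th Bernoulli polynomial has no root. As they point out, there are no such primes when $k$ is odd.

\begin{thm}\label{thm:2}
Let $k\ge3$ be odd. There is $\delta=\delta(k)>0$ such that the number of positive integers $d\le H$ for which
\[
(x+1)^k+(x+2)^k+\cdots+(x+d)^k=z^k,\qquad x,~z\in\Z,\quad x\ge0,
\]
has a solution is $O(H^{1-\delta})$.
\end{thm}

Together with \cite{PS}, this shows that these $d$ have density zero for every $k\ge2$.

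In both proofs a solution gives an integer vector that is unusually close to an algebraic subspace. We cannot rule this out for any one curve. However, the subspace varies analytically with the curve, and we show that few curves in a short segment of the family can have such vectors of comparable size. By \eqref{eq:baker}, only $O(\log H)$ sizes need to be considered.

The auxiliary function and the Wronskian in Section~\ref{sec:gap} are in the tradition of Thue, Siegel and Shidlovskii, and of Bombieri's work on $G$-functions \cite{Bo}. Working in short segments is an idea from the determinant method \cite{BP,HB2}. The passage from a point to a pencil of quadrics is Bhargava's \cite{Bh}, building on Wood \cite{Wo}. Lemma~\ref{lem:reduce} is a form of his cusp estimate, phrased with a quadratic form attached to the pencil, as in Laga and Thorne \cite{LT}. The linear forms in Lemma~\ref{lem:medium} are chosen as in Corvaja and Zannier \cite{CZ}.

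\section{Integral points on neighbouring curves}\label{sec:gap}

For a vector or matrix, $|\cdot|$ denotes the largest modulus of an entry. Fix $m\ge2$, $C\ge1$ and $0<\gamma\le1$, and put
\[
C_1=40mC(C+1)/\gamma,\qquad \sigma=\gamma/(32mC_1).
\]
In the next two lemmas $R$ is sufficiently large in terms of $m$, $C$, $\gamma$, and implied constants depend only on these three numbers. Let $V\ge R$, and write $\ell=R^\sigma$ and $\nu=\log V/\log R$.

Let $L(s)$ be an $m\times m$ matrix that is holomorphic and invertible on the disc $|s|\le R^{1/2}$, and real for real $s$. Denote its rows by $L_j(s)$. Let $Q_1,\dots,Q_m>0$. We assume, for all $s$ in the disc and all $i$, $j$, that
\begin{equation}\label{eq:hyp}
|L(0)L(s)^{-1}|\le R^{\gamma/(16m)},\quad Q_i/Q_j\le V^C,\quad Q_1\cdots Q_m\le V^{-\gamma}|\det L(0)|.
\end{equation}
A \emph{small point} is a pair $(s_0,w)\in\Z\times\Z^m$ with $|s_0|\le\ell$ and $|L_j(s_0)w|\le Q_j$ for all $j$.

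\begin{lem}\label{lem:aux}
Put $Y=V^{-\gamma/(2m)}$. There is a non-zero row vector $a\in\Z[s]^m$ of degree $O(\nu)$ such that $b=aL^{-1}$ satisfies
\[
|b_j(s)|\le Y/Q_j\qquad(|s|\le2\ell,\quad 1\le j\le m).
\]
In particular $a(s_0)w=0$ for every small point $(s_0,w)$.
\end{lem}

\begin{proof}
Write $E=R^{\gamma/(16m)}$, $Q=\min Q_j$, $Y'=Y/Q$ and $\Pi=\prod_j(Q_j/Q)$. Put
\[
D=\lceil C_1\nu\rceil,\qquad T=D+\lceil4(C+1)\nu\rceil,
\]
so that $(T-D)/D\le\gamma/(8mC)$. Let $\cB$ be the set of real row vectors $a=\sum_{i<D}a_is^i$ with $|a_iL(0)^{-1}|\le Y'(4\ell)^{-i}$ for all $i$. By \eqref{eq:hyp}, the volume of $\cB$ is at least
\begin{equation}\label{eq:vol}
\bigl(Y'^m|\det L(0)|(4\ell)^{-mD}\bigr)^D\ge\bigl(V^{\gamma/2}\,\Pi\,(4\ell)^{-mD}\bigr)^D.
\end{equation}
Some translate of $\cB$ contains at least this many integer points. Subtracting one of them, we obtain as many integer points which lie in $2\cB$ and whose differences also lie in $2\cB$.

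If $a\in2\cB$ then $|b(s)|\le8mEY'$ for $|s|\le3\ell$. The Taylor coefficients $b_{j,i}$ of $b_j$ at $0$ are therefore real numbers of modulus at most $8mEY'(3\ell)^{-i}$. For each $j$ and each $i<T$, cut this range into intervals of length $Y(3\ell)^{-i}/(6Q_j)$. This produces at most $((97mE)^m\Pi)^T$ cells. Now
\[
(4\ell)^{mD}\le V^{\gamma/8},\qquad E^{mT/D}\le V^{\gamma/8},\qquad \Pi^{(T-D)/D}\le V^{\gamma/8},
\]
so \eqref{eq:vol} exceeds the number of cells. Let $a$ be the difference of two of our points in the same cell. For $|s|\le2\ell$ the terms with $i<T$ contribute at most $Y/(2Q_j)$ to $|b_j(s)|$.

On the circle $|s|=\rho=R^{1/2}$ we have $|b(s)|\le2mEY'(\rho/4\ell)^D$. By Cauchy's inequalities, for $|s|\le2\ell$ the terms with $i\ge T$ contribute at most
\[
4mEY'(2\ell/\rho)^{T-D}\le4mEY'V^{-C-1}\le Y/(2Q_j).
\]
This proves the first assertion. For a small point, the integer $a(s_0)w=b(s_0)L(s_0)w$ has modulus at most $mY<1$.
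\end{proof}

When $V$ is large we can also differentiate. Call a small point $(s_0,w)$ \emph{free} if the $m$ entries of $L(s)^{-1}L(s_0)w$ are linearly independent over $\C(s)$.

\begin{lem}\label{lem:gap}
Suppose further that $qL'=LG$, where $q$ and the entries of the matrix $G$ are polynomials in $\Z[s]$ of degree at most $C$ and height at most $R^C$, and $q$ has no zero in the disc. There is $C_0=C_0(m,C,\gamma)$ such that, if $R^{C_0}\le V\le\exp(R^C)$, only $O(1)$ integers $s_0$ occur in free small points.
\end{lem}

\begin{proof}
Take $a$ and $b$ from Lemma~\ref{lem:aux}, and put $a^{[i]}=q^ib^{(i)}L$. Then
\[
a^{[0]}=a,\qquad a^{[i+1]}=q\,(a^{[i]})'-iq'a^{[i]}-a^{[i]}G,
\]
so $a^{[i]}\in\Z[s]^m$ has degree at most $\deg a+Ci$.

Let $(s_0,w)$ be a free small point and let $\varphi(s)=b(s)L(s_0)w$. Freeness shows that $\varphi$ is not identically zero. As $|\varphi(s)|\le mY$ for $|s|\le2\ell$, we have $|\varphi^{(i)}(s_0)|\le i!\,mY$. Let $S=\lfloor\gamma\nu/(16mC)\rfloor$, and note that $S\le R^C$ and $|q(s_0)|\le R^{3C}$. For $i\le S$, the integer $a^{[i]}(s_0)w=q(s_0)^i\varphi^{(i)}(s_0)$ has modulus at most
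\[
R^{4CS}mY\le mV^{-\gamma/(4m)}<1.
\]
Hence $\varphi$ vanishes at $s_0$ to order greater than $S$.

Let $\beta_1,\dots,\beta_h$ be a basis of the $\C$-span of $b_1,\dots,b_m$, and let $W\not\equiv0$ be its Wronskian. As $\varphi$ is a non-zero element of this span, $W$ vanishes at $s_0$ to order at least $S-m$. Write $b=(\beta_1,\dots,\beta_h)\Gamma$, with $\Gamma$ a constant matrix of rank $h$. The matrix with rows $a^{[0]},\dots,a^{[h-1]}$ is
\[
\diag(1,q,\dots,q^{h-1})\cdot\bigl(\beta_j^{(i)}\bigr)\cdot\Gamma L.
\]
It therefore has a non-zero $h\times h$ minor, and this minor is $W$ times a holomorphic function. The minor is a polynomial of degree $O(\nu)$ that does not depend on $s_0$. For large $C_0$ we have $S-m\gg\nu$, and the lemma follows.
\end{proof}

When $V$ is a bounded power of $R$, Lemma~\ref{lem:aux} places the small points on a hypersurface of bounded degree. To exploit this we use a theorem of Heath-Brown \cite[Theorem 15]{HB} (see also \cite{BHB}). Let $F\in\Z[X_1,X_2]$ be absolutely irreducible, and let $T$ be the largest value of $B_1^{i}B_2^{j}$ over the monomials $X_1^iX_2^j$ of $F$. Then the number of integer zeros of $F$ with $|x_1|\le B_1$, $|x_2|\le B_2$ is
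\begin{equation}\label{eq:HB}
\ll_{\deg F,\epsilon}T^\epsilon\exp(\log B_1\log B_2/\log T).
\end{equation}

Let $\cY$ be an algebraic set with coordinates $(s,w_1,\dots,w_m)$. A \emph{polynomial section} of $\cY$ is a curve in $\cY$ of the form $w=w(s)\in\Q[s]^m$.

\begin{lem}\label{lem:count}
Suppose that $\cY$ is defined over $\Q$ by equations of degree at most $C$, and that all but finitely many of its fibres over the $s$-line are finite. Let $1\le\ell\le R$. Consider the integer points of $\cY$ with $|s|\le\ell$ and $|w|\le R^C$ that lie on no polynomial section. They give $O_{m,C,\epsilon}(\ell^{1/2}R^\epsilon)$ values of $s$.
\end{lem}

\begin{proof}
By B\'ezout's theorem, $\cY$ has $O(1)$ geometric components, each of bounded degree. A component inside a fibre gives one value of $s$. The other components are curves, and a curve that is not defined over $\Q$ has $O(1)$ rational points. Consider a component defined over $\Q$ which is not a polynomial section.

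If some $w_j$ is not in $\Q(s)$ on this component, then $(s,w_j)$ satisfies an absolutely irreducible equation of degree at least $2$ in $w_j$. We apply \eqref{eq:HB} with $B_1=\ell$, $B_2=R^C$ and $T\ge B_2^2$.

Otherwise some $w_j$ equals $u(s)/v(s)$, with $u$, $v\in\Z[s]$ coprime and $v$ non-constant. If there are more than $\deg u+\deg v$ values of $s$, then the corresponding points determine $(u,v)$ up to a scalar. By Cramer's rule, $u$ and $v$ then have height $R^{O(1)}$. At each of our points $v(s)$ divides the resultant of $u$ and $v$, so the divisor bound leaves $O(R^\epsilon)$ values of $s$.
\end{proof}

\section{The case $n=2$: a pencil of quadrics}

In this section and the next two, $m=2g+2\ge4$. By a \emph{pair} we mean a pair $(A,B)$ of symmetric $m\times m$ matrices, and we write $F(X)=\det(AX-B)$. We shall study the equation
\begin{equation}\label{eq:cover}
w^\tr\adj(AX-B)\,w=x-X.
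\end{equation}
Here $x$ and the column vector $w$ are the unknowns, and \eqref{eq:cover} is to hold identically in $X$. Note that any solution has $w\ne0$.

\begin{lem}\label{lem:pencil}
Let $f\in\Z[X]$ have degree $m$, and let $f(x)=z^2$ with $x$, $z\in\Z$. Then there are an integral pair $(A,B)$ with $F=\pm f$ and a vector $w\in\Z^m$ satisfying \eqref{eq:cover}.
\end{lem}

\begin{proof}
After translating $X$ we may suppose that $x=0$, so that $f=\sum f_iX^i$ with $f_0=z^2$. Let $K$ be the $g\times(g+1)$ matrix with $K_{i,i}=-1$, $K_{i,i+1}=X$ and all other entries zero. Its first $g$ columns have determinant $\pm1$, and it annihilates $v=(X^g,\dots,X,1)^\tr$. Replacing the last basis vector by $v$, we find that
\[
\det\begin{pmatrix}0&K\\K^\tr&N'\end{pmatrix}=(-1)^g\,v^\tr N'v
\]
for any symmetric matrix $N'$ of size $g+1$. Let $\mathbf e=(0,\dots,0,1)^\tr\in\Z^{g+1}$, and put
\[
N=\diag(f_mX+f_{m-1},\dots,f_2X+f_1),\qquad
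M=\begin{pmatrix}-X&0&z\mathbf e^\tr\\0&0&K\\z\mathbf e&K^\tr&N\end{pmatrix}.
\]
Then
\[
\det M=-X(-1)^gv^\tr(N+z^2\mathbf e\mathbf e^\tr/X)v=(-1)^{g+1}f.
\]
Deleting the last row and column of $M$ leaves a matrix of determinant $(-1)^{g+1}X$. As $m$ is even, replacing $M$ by $-M$ changes the sign of $\adj M$ but not of $\det M$. So we may take $AX-B=\pm M$ and $w=(0,\dots,0,1)^\tr$.
\end{proof}

The conclusion of the lemma is preserved under $(A,B,w)\mapsto(\Gamma^\tr A\Gamma,\Gamma^\tr B\Gamma,\Gamma^\tr w)$ for $\Gamma\in\GL_m(\Z)$.

Let $\Delta=\det A\cdot\disc F$, and suppose that $\Delta\ne0$. Let $\theta_1,\dots,\theta_m$ be the roots of $F$. The matrix $\adj(A\theta_i-B)$ is symmetric of rank one. Hence it equals $p_i^\tr p_i$ for a complex row vector $p_i$, which is unique up to sign. Let $P$ be the matrix with rows $p_i$. We have $(A\theta_i-B)p_i^\tr=0$, and $p_iAp_i^\tr=F'(\theta_i)$ by the formula for the derivative of a determinant. Thus
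\begin{equation}\label{eq:diag}
PAP^\tr=\diag(F'(\theta_i)),\qquad PBP^\tr=\diag(\theta_iF'(\theta_i)).
\end{equation}
Both sides of \eqref{eq:cover} have degree less than $m$, so \eqref{eq:cover} is equivalent to
\begin{equation}\label{eq:roots}
(p_iw)^2=x-\theta_i\qquad(1\le i\le m).
\end{equation}

\section{The case $n=2$: reducing the pencil}

\begin{lem}\label{lem:reduce}
There is $c=c(m)$ with the following property. Let $0<\eta\le1/2$. With $O_{m,\eta}(H^{m+1-\eta})$ exceptions, every $f$ of degree $m$ and height at most $H$ that takes a square value is irreducible, and the pair in Lemma~\ref{lem:pencil} can be chosen with $|A|,|B|\le H^{1/m+c\eta}$.
\end{lem}

\begin{proof}
We discard the $f$ that are reducible over $\Q$, of which there are classically $O(H^{m+1/2})$. We also discard those whose leading coefficient has modulus less than $H^{1-\eta}$. For the others, $|\theta_i|\le2H^\eta$.

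For $v\in\R^m$ write $v=P^\tr\xi$, and put $\|v\|^2=\sum_i|F'(\theta_i)||\xi_i|^2$. Complex conjugation permutes the $p_i$ up to sign, so the matrix of this Hermitian form is real. By \eqref{eq:diag}, its determinant is $|\det A|\le H$, and
\[
|v^\tr Av'|,\ |v^\tr Bv'|\le2H^\eta\|v\|\,\|v'\|.
\]
By Hermite's theorem, $\Z^m$ has a basis $v_1,\dots,v_m$ with $\|v_1\|\le\dots\le\|v_m\|$ and $\prod\|v_i\|\ll H^{1/2}$. Let $\mu_i$ be the least number in $2^{\Z}$ that is at least $3mH^{\eta/2}\|v_i\|$. Then
\begin{equation}\label{eq:mu}
\mu_1\cdots\mu_m\ll H^{(1+m\eta)/2}.
\end{equation}

Consider the $\prod_{i<j}\mu_j/\mu_i$ bases
\[
v_j'=v_j+\sum_{i<j}n_{ij}v_i,\qquad 0\le n_{ij}<\mu_j/\mu_i.
\]
We have $\|v_j'\|\le2m\|v_j\|$, so in each of these bases $|A_{ij}|,|B_{ij}|\le\mu_i\mu_j$. At most $2^m$ bases give the same pair, since an automorphism of the pair sends each $p_i^\tr$ to $\pm p_i^\tr$. Moreover the pair determines $\pm f$. Put $l_i=\log\mu_i$. It follows that the number of $f$ with given $\mu_1,\dots,\mu_m$ is
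\begin{equation}\label{eq:orbits}
\ll\prod_{i\le j}\max(1,\mu_i\mu_j)^2\prod_{i<j}\frac{\mu_i}{\mu_j}=(\mu_1\cdots\mu_m)^{2(m+1)}\exp(-\Sigma),
\end{equation}
where
\[
\Sigma=\sum_{i<j}(l_j-l_i)-2\sum_{i\le j}\max(0,-l_i-l_j).
\]

We claim that $\Sigma\ge(l_m-l_1)/2$. First, $l_i+l_{m-i}\ge0$ for $1\le i<m$. Otherwise $AX-B$ would have an $i\times(m-i)$ block of zeros, and $f$ would be reducible. So only the terms with $i+j<m$ contribute to the second sum in $\Sigma$. For these,
\begin{equation}\label{eq:two}
\max(0,-l_i-l_j)\le l_{m-i}-l_j,\qquad \max(0,-l_i-l_j)\le l_{m-j}-l_i.
\end{equation}
Accordingly, we charge the term $(i,j)$ to the terms $(j,m-i)$ and $(i,m-j)$ of the first sum. The only terms charged twice are the $(i,m-i)$ with $i<m/2$. For these we move one charge to $(i,m)$, which is at least as large. The term $(m/2,m)$ has not been charged, so $\Sigma\ge l_m-l_{m/2}$.

Alternatively, for $(i,j)=(1,m/2)$ use the first inequality in \eqref{eq:two} twice, and charge $(m/2,m-1)$ and $(m/2,m)$. This leaves $(1,m/2)$ uncharged, so $\Sigma\ge l_{m/2}-l_1$. The claim follows.

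The inequalities $l_i+l_{m-i}\ge0$ and \eqref{eq:mu} also give $|l_i|\ll\log H$. Hence there are $O(\log^mH)$ possible tuples $(\mu_i)$. Put $c'=2m(m+1)+4$. By \eqref{eq:mu}, \eqref{eq:orbits} and the claim, the tuples with $\mu_m/\mu_1\ge H^{c'\eta}$ account for $O(H^{m+1-2\eta}\log^mH)$ polynomials. For every other tuple, $\mu_m^2\ll H^{1/m+(2c'+1)\eta}$. We may take $c=2c'+2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:1}}

Let $r=m(m+1)$ be the dimension of the space of pairs. Fix a constant $C'$. For a large parameter $R$, call an integral pair \emph{soluble} if \eqref{eq:cover} has an integer solution with $0\le x\le\exp(R^{C'})$.

\begin{lem}\label{lem:main}
There is $\delta_1=\delta_1(m,C')>0$ such that only $O(R^{r-\delta_1})$ pairs with $|A|,|B|\le R$ are soluble.
\end{lem}

\begin{proof}
The polynomial $\Delta$ is homogeneous of degree $\kappa=m(2m-1)$ in the entries of the pair. Let $\tau>0$ be sufficiently small in terms of $m$. Call $(A,B)$ \emph{good} if
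\begin{enumerate}
\item[(i)] $|\Delta(A,B)|\ge R^{\kappa-\tau}$;
\item[(ii)] $\det B\ne0$ and $A$ has distinct eigenvalues;
\item[(iii)] for each eigenvalue $\alpha$ of $A$, the polynomial $\det((A-\alpha I)X-B)$ has degree $m-1$ and distinct roots.
\end{enumerate}
By the Remez inequality, (i) fails for $O(R^{r-\tau/\kappa})$ pairs. Conditions (ii) and (iii) fail only on a hypersurface, since they are expressed by the non-vanishing of discriminants and resultants, and they hold for $A=\diag(1,\dots,m)$, $B=I$. So they exclude $O(R^{r-1})$ pairs.

We shall apply Section~\ref{sec:gap} with $\gamma=1/2$ and a large constant $C=C(m,C')$; let $\ell=R^\sigma$ be as there. We claim that, for a good pair $(A,B)$, only $O(\ell^{2/3})$ of the pairs
\[
(A+sI,B),\qquad s\in\Z,\quad|s|\le\ell,
\]
are soluble. The box $|A|,|B|\le R$ is covered by $O(R^r/\ell)$ runs of $\lfloor\ell\rfloor$ consecutive points in the direction $(I,0)$, so the claim implies the lemma.

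\medskip\noindent\emph{Step 1: solutions give small points.}
Let $F$, $\theta_i$, $p_i$ and $P$ now refer to $(A+sI,B)$. On the disc $|s|\le R^{1/2}$ we have $|\Delta|\gg R^{\kappa-\tau}$. So the $\theta_i$ and $p_i$ may be chosen holomorphic there, with $2^m$ choices for the signs of the $p_i$. We also have
\[
|\det(A+sI)|\gg R^{m-\tau},\qquad|\disc F|\gg R^{\kappa-m-\tau},
\]
and hence $|\theta_i|\ll R^\tau$. By \eqref{eq:diag},
\[
|\det P|^2=|\disc F|\,|\det(A+sI)|^{1-m}\gg R^{m(m-1)-\tau}.
\]
The definition of $p_i$ and Cramer's rule now give
\begin{equation}\label{eq:P}
|P|\ll R^{(m-1)/2+O(\tau)},\qquad|P^{-1}|\ll R^{-(m-1)/2+O(\tau)}.
\end{equation}

Let $(x,w)$ be a solution for $s=s_0$, as in the definition of solubility. As $|w|\ge1$, \eqref{eq:roots} and \eqref{eq:P} show that $x\ge R^{m-1-O(\tau)}\ge R^2$. Choose the signs so that
\begin{equation}\label{eq:near}
p_i(s_0)w=\sqrt{x-\theta_i(s_0)}=\sqrt x+O(R^\tau/\sqrt x),
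\end{equation}
with the principal square root. Let $i\mapsto i^*$ be the involution with $\overline{\theta_i(s)}=\theta_{i^*}(s)$ for real $s$. Then $\overline{p_i(s)}=\pm p_{i^*}(s)$. The sign is $+$ at $s_0$ by \eqref{eq:near}, and hence for all real $s$ in the disc.

Choose an invertible matrix $J$, depending only on the involution, whose rows $(y_1,\dots,y_m)$ satisfy $y_{i^*}=\overline{y_i}$, whose first row is $(1,\dots,1)$, and whose other rows have sum zero. Then $L=JP$ is real for real $s$, and
\[
|L_1(s_0)w|\ll x^{1/2},\qquad|L_j(s_0)w|\ll R^\tau x^{-1/2}\quad(j\ge2).
\]
Choose $V$ of the form $R^{2(5/4)^h}$, with $h\ge0$ an integer, such that $V\le x<V^{5/4}$. There are $O(\log R)$ possible values of $V$. Put
\[
Q_1=V^{2/3},\qquad Q_2=\dots=Q_m=V^{-4/9}.
\]
Then $(s_0,w)$ is a small point. As $m\ge4$ we have $Q_1\cdots Q_m\le V^{-2/3}$, while $|\det L(0)|\ge1$. Together with \eqref{eq:P}, this gives \eqref{eq:hyp}. We now fix the signs and $V$, and count the $s_0$.

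\medskip\noindent\emph{Step 2: large $V$.}
Regard $P$ for a moment as an algebraic function of a generic pair, and let $\partial$ be the derivative in the direction $(I,0)$. Galois conjugation over the field of rational functions with coefficients in $\Q$ permutes the rows of $P$ up to sign. So it fixes $P^{-1}\partial P$, whose entries are therefore rational functions over $\Q$. They are regular where $\Delta\ne0$. It follows that $L$ satisfies an equation $qL'=LG$ as in Lemma~\ref{lem:gap}, with $q$ a constant times a power of $\Delta(A+sI,B)$.

We show that the small points of Step 1 are free. Suppose that $a\in\C[s]^m$ and $a(s)P(s)^{-1}P(s_0)w\equiv0$. Writing $(c_1,\dots,c_m)=aP^{-1}$, we have
\begin{equation}\label{eq:rel}
\sum_jc_j(s)\sqrt{x-\theta_j(s_0)}\equiv0.
\end{equation}
Fix $i$. The algebraic function $\theta_i(s)$ is non-zero by (ii), and all its branches tend to $0$ as $s\to\infty$. It therefore has a pole above a finite point, which must be $s=-\alpha$ for an eigenvalue $\alpha$ of $A$. Continue \eqref{eq:rel} analytically to a punctured neighbourhood of $-\alpha$, in such a way that $\theta_i$ becomes the branch with the pole.

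By (ii) and (iii), this pole is simple, and the other $\theta_j$ are holomorphic at $-\alpha$ and are simple roots of $F$ there. So $p_j$ is single-valued near $-\alpha$ for $j\ne i$. On the other hand,
\[
p_i^\tr p_i=\theta_i^{m-1}\adj(A+sI-\theta_i^{-1}B),
\]
and the last factor is holomorphic and non-zero at $-\alpha$. As $m-1$ is odd, a small loop around $-\alpha$ changes the sign of $p_i$. This loop changes the sign of $c_i$ and fixes the other $c_j$. Now \eqref{eq:rel} gives $c_i\equiv0$. As $i$ was arbitrary, $a=0$, as required.

By Lemma~\ref{lem:gap}, each $V\ge R^{C_0}$ accounts for $O(1)$ values of $s_0$.

\medskip\noindent\emph{Step 3: the remaining $V$.}
If $V<R^{C_0}$, then $x$ and $|w|$ are at most $R^{O(1)}$, and the vector $a$ of Lemma~\ref{lem:aux} has bounded degree. Let $\cY$ be the set of $(s,x,w)$ that satisfy $a(s)w=0$ and equation \eqref{eq:cover} for the pair $(A+sI,B)$.

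Suppose that $a(s)\ne0$ and $\Delta(A+sI,B)\ne0$. On the fibre of $\cY$ over $s$, \eqref{eq:roots} gives $\sum_j\pm c_j\sqrt{x-\theta_j}=0$, where $(c_j)=aP^{-1}\ne0$. The functions $\sqrt{x-\theta_j}$ of $x$ have different branch points, so they are linearly independent. Hence the fibre is finite.

Next, $\cY$ has no polynomial section. Indeed, for large real $s$ the matrix $A+sI$ is positive definite. The coefficient of $X^{m-1}$ in \eqref{eq:cover} gives $w^\tr\adj(A+sI)w=0$, and this has no real solution $w\ne0$.

By Lemma~\ref{lem:count}, this $V$ accounts for $O(\ell^{1/2}R^\epsilon)$ values of $s_0$. Summing over the signs and over $V$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Replacing $f(X)$ by $f(-X)$, we need only count the $f$ that have a solution with $x\ge0$. Let $R=H^{1/m+c\eta}$. Apart from the exceptions in Lemma~\ref{lem:reduce}, each such $f$ equals $\pm F$ for an integral pair with $|A|,|B|\le R$ for which \eqref{eq:cover} holds with this $x$. By \eqref{eq:baker} the pair is soluble, with $C'=mc_2+1$. So the number of $f$ is
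\[
\ll H^{m+1-\eta}+R^{r-\delta_1}\ll H^{m+1-\eta}+H^{m+1+cr\eta-\delta_1/m}.
\]
As $\delta_1$ does not depend on $\eta$, the theorem follows on taking $\eta$ small.
\end{proof}

\section{The case $n=k$: small solutions}

From now on $k\ge3$ is odd, $H$ is large, and $H<d\le2H$. Given a solution as in Theorem~\ref{thm:2}, put $u=2x+d+1$ and $y=2z$. Then $u>d$, and
\begin{equation}\label{eq:Phi}
y^k=\sum_{i=1}^d(u+2i-d-1)^k=\Psi(u+d)-\Psi(u-d)=d\,\Phi(u,d).
\end{equation}
Here $\Psi(X)=\frac{2^k}{k+1}B_{k+1}\bigl(\frac{X+1}2\bigr)$ is an even polynomial, $B_{k+1}$ being the Bernoulli polynomial. Thus $\Phi\in\Q[u,d]$ is odd in $u$, even in $d$, of total degree $k$, and monic of degree $k$ in $u$. For example, $\Phi=u(u^2+d^2-1)$ when $k=3$.

The leading form of $\Phi$ is proportional to $((u+d)^{k+1}-(u-d)^{k+1})/d$. Its roots $u/d$ are distinct, and the only real one is $0$. In particular, $\Phi(\cdot,d)$ has distinct roots for all but finitely many $d$.

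\begin{lem}\label{lem:nosec}
If $u$, $y\in\Q[d]$ satisfy $y^k=d\,\Phi(u,d)$, then $u$ is a constant and $\Phi(u,0)=0$.
\end{lem}

\begin{proof}
If $u$ is not constant then $\Phi(u,d)$ has degree $k\deg u$. (For $\deg u=1$ this is because the leading form has no non-zero real root.) The degree of $y^k$ would then be $1$ modulo $k$, which is impossible. So $u$ is constant. As $d\mid y$, it follows that $d\mid\Phi(u,d)$.
\end{proof}

Our solutions have $u>H$, so none of them comes from such a polynomial solution.

Let $c$ be a common denominator for the coefficients of $\Phi$. By \eqref{eq:Phi}, both $u$ and $d$ divide $cy^k$. Write $d=d_1e$, where $d_1$ is the product of the primes dividing $d$ but not $c$. Then $t=y/d_1$ is an integer, and
\begin{equation}\label{eq:t}
t^kd^{k-1}=e^k\,\Phi(u,d).
\end{equation}
Let $\epsilon>0$ be small in terms of $k$; it will be fixed in Lemma~\ref{lem:medium}. If $e>H^\epsilon$ then $d$ has a square divisor exceeding $H^\epsilon/c$. This happens for only $O(H^{1-\epsilon/2})$ values of $d$, which we discard. Put $\beta=1/(2k-4)$.

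\begin{lem}\label{lem:small}
Only $O(H^{9/10})$ of the remaining $d$ have a solution with $u\le H^\beta d$.
\end{lem}

\begin{proof}
By \eqref{eq:Phi}, $d<y\le2d^{1/k}u$. Hence $e<t\ll H^{\epsilon+1/k+\beta}$, and there are $O(H^{2\epsilon+1/k+\beta})$ pairs $(e,t)$. Fix one of them.

Suppose that $k\ge5$. Lemmas~\ref{lem:count} and~\ref{lem:nosec}, applied to the curve \eqref{eq:t} with $s=d$ and $\ell=R=2H$, leave $O(H^{1/2+\epsilon})$ values of $d$. The total is $O(H^{13/15+3\epsilon})$.

If $k=3$, then \eqref{eq:t} reads
\[
d^2(t^3-e^3u)=e^3u(u^2-1).
\]
So $t^3-e^3u$ divides $t^3(t^6-e^6)\ne0$. This leaves $O(H^\epsilon)$ values of $u$, each of which determines $d$. The total is $O(H^{5/6+3\epsilon})$.
\end{proof}

\section{Proof of Theorem~\ref{thm:2}}

We apply Section~\ref{sec:gap} with $R=H$. In each of the next two lemmas we cover $(H,2H]$ by $O(H/\ell)$ segments $d=d_0+s$, $|s|\le\ell$, where $d_0\in(H,2H]$ is an integer.

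\begin{lem}\label{lem:large}
There are $C_2$, $\delta_2>0$, depending only on $k$, such that only $O(H^{1-\delta_2})$ values of $d$ have a solution with $u\ge H^{C_2}$.
\end{lem}

\begin{proof}
Let $v=\gcd(u,y)$. As $u\mid cy^k$, we have $u\mid cv^k$, and so $v\gg u^{1/k}$. By \eqref{eq:Phi}, $|y-d^{1/k}u|\ll H^3/u$. Put
\[
w=\begin{pmatrix}u/v\\y/v\end{pmatrix},\qquad
L(s)=\begin{pmatrix}1&0\\-1&1\end{pmatrix}\begin{pmatrix}(d_0+s)^{1/k}&0\\0&1\end{pmatrix}.
\]
For $d=d_0+s_0$ we obtain
\[
|L_1(s_0)w|\ll Hu^{1-1/k},\qquad|L_2(s_0)w|\ll H^3u^{-1-1/k}.
\]
Suppose that $H^{16k}\le V\le u<V^{1+1/(4k)}$. Then $(s_0,w)$ is a small point for
\[
Q_1=V^{1-1/(2k)},\qquad Q_2=V^{-1-3/(4k)},
\]
and \eqref{eq:hyp} holds with $\gamma=1/k$. Moreover $k(d_0+s)L'=L\diag(1,0)$. The point is free, because both entries of $w$ are non-zero and $(d_0+s)^{1/k}\notin\C(s)$.

By \eqref{eq:baker} we have $\log u\le H^{O(1)}$, so $O(\log H)$ values of $V$ suffice. Take $C_2=\max(16k,C_0)$. Lemma~\ref{lem:gap} then leaves $O(\log H)$ values of $d$ in each segment.
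\end{proof}

\begin{lem}\label{lem:medium}
For sufficiently small $\epsilon$ there is $\delta_3>0$ such that only $O(H^{1-\delta_3})$ values of $d$ with $e\le H^\epsilon$ have a solution with $H^\beta d<u<H^{C_2}$.
\end{lem}

\begin{proof}
Put $\lambda=1/d$, $\omega=u/d$ and $\zeta=t/(ed^{1/k})$. Then \eqref{eq:t} becomes $\zeta^k=\phi(\omega,\lambda)$, where $\phi\in\Q[\omega,\lambda]$ is monic of degree $k$ in $\omega$. So $\zeta$ is given by a Laurent series $\omega+\cdots$ in $1/\omega$ with coefficients in $\Q[\lambda]$. This series converges uniformly for $|\lambda|\le1$ and large $\omega$.

Let $N$ be a large integer, and consider the $m=kN+O_k(1)$ exponents $(i,j)$ with $0\le i<k$, $j\ge0$ and $i+j\le N$. Each $\omega^i\zeta^j$ is a Laurent series of degree at most $N$ in $\omega$. Apply row reduction, over the principal ideal domain $\Q[\lambda]$, to their coefficients of $\omega^N,\dots,\omega^{N-m+2}$. This gives $U\in\GL_m(\Q[\lambda])$ such that the $h$-th entry of $U(\lambda)(\omega^i\zeta^j)_{i,j}$ is $O(\omega^{N+1-h})$.

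Fix $e$, and fix a power $W$ of $2$ with $W\le\omega<2W$. Put
\[
w=(u^it^j)_{i,j}\in\Z^m,\qquad L(s)=U(1/d)\diag(d^{-i-j/k}e^{-j}),\qquad d=d_0+s.
\]
The solutions give small points with $Q_h\asymp W^{N+1-h}$, and $L(0)L(s)^{-1}$ is bounded. Summing the exponents, we obtain
\[
\frac{Q_1\cdots Q_m}{|\det L(0)|}\ll_N W^{-k(k-2)N^2/2+O_k(N)}\,H^{(1+k\epsilon)N^2/2+O_k(N)}.
\]
We have $W\gg H^\beta$ and $k(k-2)\beta\ge3/2$, and we may suppose that $k\epsilon\le1/4$. So the right-hand side is $O_N(H^{-N^2/8+O_k(N)})$. For a suitable $N=N(k)$, condition \eqref{eq:hyp} therefore holds with $V=H$, $\gamma=1$ and $C=C(k)$. In particular $\sigma$ does not depend on $\epsilon$.

Lemma~\ref{lem:aux} gives a non-trivial relation $\sum a_{ij}(s)u^it^j=0$ of bounded degree, valid for all these solutions in the segment. For all but finitely many $s$, the curve \eqref{eq:t} in the $(u,t)$-plane is absolutely irreducible of degree $k$ in $u$, whereas the relation is non-zero of degree less than $k$ in $u$. The two then meet in finitely many points.

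By Lemmas~\ref{lem:count} and~\ref{lem:nosec}, there are $O(\ell^{1/2}H^\epsilon)$ values of $d$ in the segment. Summing over $e$ and $W$ gives $O(\ell^{1/2}H^{3\epsilon})$. This is $O(\ell^{2/3})$ once $\epsilon\le\sigma/18$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Lemmas~\ref{lem:small}, \ref{lem:large} and~\ref{lem:medium} cover all values of $u$. Together with the $O(H^{1-\epsilon/2})$ discarded values, they leave $O(H^{1-\delta})$ integers $d$ in $(H,2H]$. Summing over dyadic ranges completes the proof.
\end{proof}

\section{The equation $f(x)=z^n$ with other exponents}

We expect that almost all polynomials of any fixed degree $m\ge3$ take no perfect power value at all, but we have not proved this. Theorem~\ref{thm:1} covers even $m$ and even $n$, and it says nothing about rational points. Likewise, Theorem~\ref{thm:2} covers \eqref{eq:sum} only when $k\mid n$.

The lemmas of Section~\ref{sec:gap} do not involve the exponent. The restriction comes from the descent. For $n=2$, the relevant covering curves are indexed by lattice points in a box of essentially the right volume, so a large set of them must meet some short segment many times. We do not know such a parametrization for general $n$. Finding one appears to be the main step towards the full statement.

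\end{document}
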